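# A constant-factor approximation for Euler genus, and hardness of orientable genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that embeds any graph of Euler genus $g$ in a surface of Euler genus $O(g)$. We also show that the orientable genus of cubic graphs is at least as hard to approximate as Min-UnCut. This proves Mohar's conjecture that the problem is APX-hard. Combined with a recent hardness theorem for Min-UnCut, it rules out every constant factor for orientable genus unless P = NP.

## 1. Introduction

The *Euler genus* $\mathrm{eg}(G)$ is the minimum of $2-\chi(\Sigma)$ over all closed connected surfaces $\Sigma$ in which $G$ embeds. The *orientable genus* $\gamma(G)$ is the minimum number of handles of an orientable surface in which $G$ embeds. Both are NP-hard to compute [Th89, Th97].

### Previous results

Whether Euler genus has a constant-factor approximation was left open in [CS, KS15]. The best results we know of, for $n$-vertex graphs of Euler genus $g$, are the following.

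- **General graphs.** Kawarabayashi and Sidiropoulos [KS15] compute an embedding of Euler genus $O(g^{256}\log^{189}n)$. They deduce an $O(n^{1-\alpha})$-approximation for some $\alpha>0$.
- **Bounded degree.** Following [CKK, CS], Kawarabayashi and Sidiropoulos [KS19] obtained a polylogarithmic approximation.
- **Denser graphs.** Euler's formula gives a constant factor when the average degree is at least a fixed number greater than 6. Jing and Mohar [JM] give an approximation scheme for graphs with $\Omega(n^2)$ edges.

For orientable genus, Jing and Mohar call constant-factor approximability at average degree at most 6 "the major open problem". They also record Mohar's 2018 conjecture that approximating the genus of cubic graphs is APX-hard [JM, Conjecture 1.1].

### New results

**Theorem 1.** There are an absolute constant $C$ and a deterministic polynomial-time algorithm that embeds any given graph $G$ in a surface of Euler genus at most $C\cdot\mathrm{eg}(G)$.

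The same follows for nonorientable genus, which differs from Euler genus by at most one. The constant $C$ and the exponent in the running time are very large, and we do not optimize them.

Let $\mathrm{uc}(H)$ be the least number of monochromatic edges in a 2-colouring of the vertices of $H$. Computing it is the Min-UnCut problem.

**Theorem 2.** Given a connected graph $H$ with $m\ge1$ edges and an odd integer $w\ge3$, one can construct, in time polynomial in $m$ and $w$, a cubic graph $G$ with
$$(w-1)\,\mathrm{uc}(H)\ \le\ 2\gamma(G)\ \le\ (w-1)\,\mathrm{uc}(H)+m .$$

**Corollary 3.** The orientable genus of cubic graphs is (a) APX-hard, and (b) NP-hard to approximate within any constant factor.

Part (b) uses the 2026 preprint [OAI]. Nothing else in this paper depends on that preprint.

### The idea

To bound maximum planar subgraphs, Chimani and Wiedera [CW] replace the faces of an unknown embedding by a family of cycles that uses each edge at most twice. They then apply Euler's formula to this family.

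We use this relaxation to construct embeddings. If the cycles are counted by their rank, as in Mac Lane's planarity criterion [Mac, BD], the relaxation loses at most a factor of 2 for Euler genus (Lemma 4). It involves no rotations or orientations, so cycles from different drawings can be combined.

The algorithm turns an embedding of Euler genus $k$ into one of Euler genus $k/2+O(g)$ in three steps.

1. Use the current embedding to divide the graph into planar clusters joined by $O(k)$ bundles of edges that run side by side (§4).
2. Make the graph planar with $O(\varepsilon k)+O_\varepsilon(g)$ bundle deletions and vertex splits (§5).
3. Restore each deleted bundle at constant cost, however many edges it has (§6).

The difficulty in step 3 is that the new planar drawing may scramble the order of a bundle. The cycle relaxation turns this into a routing problem in a cactus.

## 2. Preliminaries

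Graphs are simple unless called multigraphs or maps. Embeddings are represented by rotation systems with edge signatures [MT]. We write $Z(G)$ for the cycle space over $\mathbb F_2$. The notation $O(\cdot)$ hides absolute constants only.

Euler genus does not increase under taking minors. We also use the following facts.

- **(F1)** An $n$-vertex graph of Euler genus at most $g$ has at most $3(n+g)$ edges, and at most $2(n+g)$ if it is bipartite. This follows from Euler's formula.
- **(F2)** If $G_1$ and $G_2$ have at most two common vertices, then $\mathrm{eg}(G_1\cup G_2)\ge \mathrm{eg}(G_1)+\mathrm{eg}(G_2)$ ([Ar, Mi]; see [JW, Lemma 2]).
- **(F3)** An $n$-vertex graph of maximum degree $d$ and Euler genus $g$ can be made planar by deleting $O(\sqrt{dgn})$ edges [DV]. An $n$-vertex planar graph has a set of $O(n/\sqrt r)$ vertices whose deletion leaves components with at most $r$ vertices [LT]. We need only the existence of these sets.

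Call $G$ *reduced* if it is 2-connected and nonplanar, and $G[W\cup\{u,v\}]+uv$ is nonplanar for all distinct vertices $u,v$ and every component $W$ of $G-\{u,v\}$.

It suffices to prove Theorem 1 for reduced graphs. Embeddings of the blocks combine with their Euler genera adding, so by (F2) we may assume that $G$ is 2-connected and nonplanar. If some $G[W\cup\{u,v\}]+uv$ is planar, replace $G$ by its 2-connected minor $(G-W)+uv$. Any embedding of this minor gives an embedding of $G$ in the same surface, by drawing $W$ next to the edge $uv$. Repeat until the graph is reduced.

## 3. From cycles to embeddings

A *packing* in $G$ is a multiset of elements of $Z(G)$ such that every edge belongs to at most two of them. Its *defect* is $\dim Z(G)$ minus its rank.

**Lemma 4.** Given a packing of defect $\delta$ in a connected graph $G$, one can compute in polynomial time an embedding of $G$ of Euler genus at most $2\delta$.

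*Proof.* Let $G$ have $n$ vertices and $m$ edges. Decompose each member of the packing into edge-disjoint cycles. This does not lower the rank, so we can keep $f=m-n+1-\delta$ linearly independent cycles.

The *link* of a vertex $v$ is the multigraph on the edges at $v$ in which each kept cycle through $v$ joins its two edges at $v$. It has maximum degree at most 2. While some link is disconnected and has a component that is a cycle, split the vertex in two, giving that component its own vertex. Suppose we make $t$ splits and the resulting graph $G'$ has $c$ components. The kept cycles remain independent cycles in $G'$.

Each link is now a single cycle or a disjoint union of paths. Choose at each vertex a rotation extending its link, so that every kept cycle through the vertex occupies its own corner. The at most two cycles through an edge occupy different sides of it at each end. We can therefore choose the signature of each edge so that every kept cycle bounds a face.

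In each component the face boundaries sum to zero. Since the kept cycles are independent, each component has at least one further face. Put $s=t-c+1$. The Euler genera of the embedded components sum to at most
$$2c-(n+t)+m-(f+c)=\delta-s .$$
In particular $s\le\delta$.

Now undo the splits. We can choose $c-1$ of the identifications to join different components, at no cost. Each of the other $s$ costs at most one handle. The resulting Euler genus is at most $\delta-s+2s\le2\delta$. ∎

## 4. Tiles, bundles and clusters

In §§4–6, $G$ is a reduced graph, $g=\mathrm{eg}(G)\ge1$, and we are given a cellular embedding of $G$ in a surface $\Sigma$ of Euler genus $k$. The algorithm does not need to know $g$. Set $\Delta=34$.

Start with the map $M=G$ on $\Sigma$, and apply the following operations as long as possible.

- **(A)** If a face of length two is bounded by two distinct edges, merge them into one edge.
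- **(B)** If an edge $xy$ has no parallel edge and $\deg x+\deg y-2\le\Delta$, contract it.

From now on $M$ denotes the final map, and we call its vertices *nodes*. It is loopless and cellular. All its faces have length at least 3, because (A) does not apply and $\Sigma$ is not a sphere.

Picture the nodes as discs and the edges as bands. Operation (A) unites two bands with the face between them, forming a band. Operation (B) unites two discs with the only band between them, forming a disc.

Thus each node represents a set of vertices of $G$, its *tile*. Each edge of $M$ represents a linearly ordered set of edges of $G$, its *bundle*. The tiles partition $V(G)$, and the bundles partition the edges between different tiles. Both operations preserve the following properties.

- **(T1)** Each tile $T$ induces a connected graph drawn in a disc $D_T$. The edges leaving $T$ cross the boundary of $D_T$. Each bundle at $T$ crosses it consecutively, in its own order or the reverse.
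- **(T2)** A tile with more than one vertex is incident with at most $\Delta$ bundles.

Call a node *small* if its degree is at most 18, and a *hub* if its degree exceeds $\Delta$. By (T2), hubs are single vertices of $G$. A *2-cycle* is a pair of parallel edges of $M$. We make two observations.

**(O1)** *Adjacent small nodes lie on a common 2-cycle.* Otherwise (B) applies.

**(O2)** *A node $y$ of degree at most 2 lies on a 2-cycle whose other node is not a hub.*

To prove (O2), let $T$ be the tile of $y$, and suppose that all neighbours of $y$ are hubs. If there is only one, say $u$, then 2-connectivity gives $V(G)=T\cup\{u\}$, and $G$ is planar by (T1). If there are two, say $u$ and $v$, then $G[T\cup\{u,v\}]+uv$ is planar by (T1). Both cases contradict that $G$ is reduced. So $y$ has a neighbour $x$ of degree at most $\Delta$. Since (B) does not apply, $xy$ has a parallel edge.

The next lemma is a count in the style of Kotzig's light-edge theorem.

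**Lemma 5.** Cut $\Sigma$ along a possibly empty set of node-disjoint 2-cycles, and let $P$ be one of the resulting connected surfaces. Let $p$ be its total boundary length, and let $z$ be the number of its interior nodes of degree 2. If no two small interior nodes are adjacent, then the total length $L$ of the faces in $P$ satisfies
$$L\le114z+171\,(p-2\chi(P)).$$

*Proof.* Let $P$ have $s$ small interior nodes and $h$ other interior nodes. Put $a=p-2\chi(P)$. There are $p$ boundary nodes and $(L+p)/2$ edges. With $\ell$ ranging over the face lengths, Euler's formula gives
$$\sum(\ell-2)=2(h+s)+a .$$

A face of length $\ell\ge3$ has at most $\lfloor \ell/2\rfloor\le\ell-2$ corners at small interior nodes. By (O2), all degrees are at least 2. Hence $3s-z\le2(h+s)+a$, that is, $s\le2h+z+a$. It follows that
$$L\le3\sum(\ell-2)\le18h+6z+9a .$$
Since $h\le L/19$, the claim follows. ∎

**Lemma 6.** No 2-cycle of $M$ bounds a disc in $\Sigma$.

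*Proof.* Otherwise take a minimal such disc. A 2-cycle through one of its interior nodes would bound a smaller disc. By (O1) and (O2), Lemma 5 therefore applies with $z=0$, $p=2$ and $\chi=1$. It gives $L\le0$, which is impossible. ∎

The map $M$ can still be large, because it can contain long tubes. We group each tube into one cluster.

**Lemma 7.** In polynomial time one can partition the tiles into *clusters* such that:

1. each cluster induces a connected planar subgraph of $G$;
2. the number $N$ of bundles joining different clusters is $O(k)$;
3. a cluster incident with more than $4\Delta$ of these bundles is a single vertex of $G$.

*Proof.* Choose a maximal family $\mathcal C$ of node-disjoint 2-cycles containing no hub. Cut $\Sigma$ along $\mathcal C$ into *pieces*. By maximality and (O1), Lemma 5 applies to each piece. By maximality and (O2), each interior node of degree 2 is adjacent to a boundary node, so $z\le\Delta p$. Thus a piece $P$ has $O(p+|\chi(P)|)$ edges.

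If $\mathcal C$ is empty, then $M$ has $O(k)$ edges, and we make each tile a cluster. So assume that $\mathcal C$ is nonempty.

By Lemma 6, every piece has $\chi\le0$. These values sum to $2-k$. A piece with $\chi<0$ has at most $2-\chi\le3|\chi|$ boundary curves. A piece with $\chi=0$ is an annulus or a Möbius band, and $\Sigma$ contains at most $k$ disjoint one-sided curves. Hence the non-annular pieces have at most $4k$ boundary curves in total. Each of these has length 2 or 4, so the non-annular pieces contain $O(k)$ edges in total.

Call a cycle of $\mathcal C$ *principal* if it is one-sided or borders a non-annular piece. If there is no such cycle, declare one arbitrary cycle of $\mathcal C$ principal. There are $O(k)$ principal cycles.

Let $E_0$ consist of the edges of $M$ that lie in a non-annular piece or are incident with a node of a principal cycle. Then $|E_0|=O(k)$. Take the components of $M-E_0$ as the clusters. This gives statement 2.

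A cluster consisting of one node satisfies statements 1 and 3 by (T1) and (T2). Any other cluster lies in a component of $\Sigma$ minus the principal cycles that is made of annuli glued end to end. These annuli cannot close up cyclically, since they would then form all of $\Sigma$, whereas a principal cycle exists. So the component is an open annulus, and the cluster induces a planar subgraph of $G$.

Every edge of $M$ leaving this cluster ends on one of the at most two principal cycles bordering the annulus. There are at most $4\Delta$ such edges. ∎

## 5. Making the graph planar

A *$b$-planarization* is a planar graph obtained from $G$ in two steps:

1. delete the edges of at most $b$ bundles;
2. split some one-vertex tiles into copies, creating at most $b$ additional vertices. Each remaining bundle at a split tile is given, whole, to one copy.

We first record the standard greedy partition of a graph with small separators.

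**Lemma 8.** For all $d$ and $\varepsilon>0$ there is an integer $r=r(d,\varepsilon)$ with the following property. Given a multigraph with $n$ nodes, maximum degree at most $d$ and Euler genus at most $g$, one can find in time $n^{O(r)}$ at most $\varepsilon n+drg$ edges whose deletion leaves components with at most $r$ nodes.

*Proof.* Consider such a multigraph with $n'\ge rg$ nodes. Apply (F3) to its underlying simple graph. This shows that deleting $O(d^2n'/\sqrt r)$ edges leaves components with at most $r$ nodes. Choose $r$ so that this number is at most $\varepsilon n'/2$. By averaging, some nonempty set $A$ of at most $r$ nodes has at most $\varepsilon|A|$ edges leaving it.

The algorithm searches exhaustively for such a set, deletes the edges leaving it, and continues on the remaining nodes. When it finds none, fewer than $rg$ nodes remain, and it deletes all their edges. ∎

**Lemma 9.** For every fixed $\varepsilon\in(0,1)$ there is a constant $C_\varepsilon$ such that one can find in polynomial time a $b$-planarization with $b\le24\varepsilon N+C_\varepsilon g$.

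*Proof.* Let $Q$ be the multigraph whose nodes are the clusters and whose edges are the $N$ bundles between clusters. Its underlying simple graph is a minor of $G$. It is connected and has at least two nodes, so it has at most $2N$ nodes. Deleting an edge of $Q$ means deleting that bundle.

Define $d_0=4\Delta$ and $d_{j+1}=\lceil d_j\,r(d_j,\varepsilon)/\varepsilon\rceil$. For some $j<\lceil1/\varepsilon\rceil$, the nodes of $Q$ with degree in $(d_j,d_{j+1}]$ have total degree at most $2\varepsilon N$. Fix this $j$, and put $d=d_j$ and $r=r(d,\varepsilon)$.

Let $X$ be the set of nodes of degree greater than $d_{j+1}$. By Lemma 7 they are single vertices of $G$. Since $|X|\le2N/d_{j+1}$, we have
$$dr|X|\le2\varepsilon N. \tag{1}$$
Put $y=|X|+g$.

**Step 1.** Delete the at most $2\varepsilon N$ edges at nodes with degree in $(d_j,d_{j+1}]$. Delete the edges inside $X$. These are single edges of $G$, so (F1) bounds their number by $3y$. Then apply Lemma 8 to what remains of $Q-X$, deleting at most $2\varepsilon N+drg$ further edges.

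Call the resulting components of $Q-X$ *islands*. The *anchors* of an island are its remaining neighbours in $X$. To *dissolve* an island is to delete all remaining edges of $Q$ incident with its nodes. There are at most $dr$ of them.

**Step 2.** Dissolve all islands with at least three anchors. Suppose there are $p$ of them. Contracting each to a vertex gives a bipartite minor of $G$ with $p+|X|$ vertices and at least $3p$ edges. By (F1), $p\le2y$.

**Step 3.** For each pair $\{u,v\}$ that is the anchor set of an island, dissolve one such island. These pairs are the edges of a minor of $G$ on $X$, so there are at most $3y$ of them.

**Step 4.** For each remaining island $I$, let $H_I$ be the subgraph of $G$ formed by its clusters, its anchors and its undeleted bundles. If $I$ has two anchors $u,v$, add the edge $uv$ to $H_I$. Dissolve $I$ if $H_I$ is nonplanar.

The union of all the graphs $H_I$ is a minor of $G$, because the islands dissolved in Step 3 supply the added edges. Each $H_I$ meets the union of the others in at most two vertices. By (F2) and induction, Step 4 dissolves at most $g$ islands.

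**Step 5.** For each anchor pair $\{u,v\}$, create new copies of $u$ and $v$. Attach the surviving islands with this anchor pair to the new copies instead of the originals. This creates at most $6y$ vertices.

Every component of the resulting graph is a subgraph of one of the following:

- a single cluster;
- a planar graph $H_I$ without anchors;
- a union of planar graphs $H_I$ glued at one common vertex;
- a union of planar graphs $H_I$ glued along one common edge.

All of these are planar. The number of deleted bundles is at most
$$4\varepsilon N+3y+drg+dr(5y+g)\le4\varepsilon N+10dry\le24\varepsilon N+10drg,$$
where the last step uses (1). The same bound covers the $6y$ new vertices. Finally, $dr$ is bounded in terms of $\varepsilon$ alone. ∎

## 6. Restoring the bundles

Fix a $b$-planarization $G_1$ and an arbitrary drawing of it on the sphere. This drawing need not agree with the given embedding of $G$, even inside a tile. Each edge has two *sides* in the drawing, and each side lies on one face of $G_1$.

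A *demand* is a pair of consecutive edges of a bundle. To *route* it in an incident tile $T$ is to choose a path in $G[T]$, possibly of length zero, between the ends of its two edges in $T$.

**Lemma 10 (rerouting).** Let $T$ be a tile with more than one vertex and no deleted bundle. Colour its bundles red and blue, so that bundles leading to the same tile have the same colour. In polynomial time one can mark $O(1)$ faces of $G_1$ and route in $T$ all but $O(1)$ demands of the red bundles, so that the following holds.

Each use of an edge by a route is charged to a side of that edge. No side is charged twice. Every charged side lies on a face of $G_1$ that is marked or is incident with a red edge.

*Proof.* Each bundle at $T$ leads to a connected subgraph of $G_1-T$, namely a tile or a copy of a split vertex. Call this subgraph its *target*. Each bundle therefore lies in a single face of the drawing of $G[T]$ inherited from $G_1$. By (T2), at most $\Delta$ faces of $G[T]$ contain bundles. We treat each such face $\varphi$ separately, charging only sides that face $\varphi$.

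*Two cyclic orders.* Call the edges leaving $T$ into $\varphi$ *terminals*. We may assume that there are at least two. They have a cyclic order $\sigma$ along the boundary walk of $\varphi$, and a cyclic order $\tau$ along the boundary of $D_T$.

In $\tau$, each bundle is an interval. In $\sigma$, the terminals of two different targets cannot alternate in the pattern $xyxy$, since the targets are disjoint connected subgraphs inside the open disc $\varphi$. A sequence on at most $\Delta$ symbols with no such alternation has at most $2\Delta$ maximal constant intervals. So $\sigma$ divides into at most $2\Delta$ intervals, each with one target and hence one colour. Call these *runs*.

The terminals cut the boundary walk of $\varphi$ into *segments*, one for each gap of $\sigma$. A segment together with its two terminals is part of a facial walk of $G_1$. Call a segment *blue* if both its terminals are blue. In the rest of this proof, "demand" means a demand of a red bundle in $\varphi$.

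*The cactus.* Let $K$ be the boundary graph of $\varphi$ with each bridge doubled. Its edges correspond to the sides facing $\varphi$. It is connected, each of its edges lies on exactly one cycle, and the boundary walk is an Euler tour of $K$.

A *2-cut* is a pair of edges on the same cycle of $K$. Deleting it leaves two components, and so divides the terminals into two sets. These sets are intervals of $\sigma$, because the tour crosses the cut exactly twice. They are also intervals of $\tau$, because the two components give disjoint connected subgraphs drawn in $D_T$.

Say that a 2-cut *separates* a demand or segment if it separates its two terminals. A 2-cut separates at most two demands and at most two segments.

*Discarding.* We discard two kinds of objects.

- Discard each demand separated by some 2-cut that splits no red run. Such cuts divide the red terminals in at most $2^{2\Delta}$ ways, so we discard at most $2\cdot2^{2\Delta}$ demands.
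- Discard each blue segment separated by some 2-cut that splits no blue bundle. In the same way, we discard at most $2\cdot2^{\Delta}$ segments. Mark their faces in $G_1$.

Call the remaining demands and the remaining blue segments *requests*. We claim that
$$\text{every 2-cut separates at most two requests.} \tag{2}$$

Suppose a 2-cut separates two demands. These are then the only gaps of $\tau$ it separates, so it splits no blue bundle. Hence it separates no remaining blue segment. Similarly, a 2-cut that separates two blue segments splits no red run, and so separates no remaining demand. This proves (2).

*Routing on one cycle.* Let $C$ be a cycle of $K$. The *branch* at a vertex $x$ of $C$ is the component of $K-E(C)$ containing $x$. Call $x$ *occupied* if a terminal is attached to its branch. If fewer than two vertices are occupied, no demand needs $C$. Otherwise the occupied vertices cut $C$ into *arcs*.

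The tour goes around $C$ once, traversing each branch completely when it reaches it. So each arc lies in exactly one segment. That segment joins the branches at the two ends of the arc, and it uses no other edge of $C$. If the segment is a request, assign it to this arc.

Now consider a remaining demand whose terminals lie in the branches at distinct vertices $x,y$ of $C$. We show that $x$ and $y$ are the ends of an arc. If not, there are occupied vertices in the cyclic order $x,z,y,z'$. One 2-cut separates $\{x,z\}$ from $\{y,z'\}$, and another separates $\{x,z'\}$ from $\{y,z\}$. Both divide $\tau$ into intervals. Hence a terminal at $z$ and a terminal at $z'$ alternate in $\tau$ with the two terminals of the demand. This is impossible, as the latter are consecutive in $\tau$. Assign the demand to an arc with ends $x,y$.

Given two distinct arcs, pick one edge from each. This 2-cut separates every request assigned to either arc. By (2), there are only two cases.

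- Every arc has at most one request. Route each demand along its own arc.
- One arc has two requests and all other arcs have none. At least one of the two is a demand. Route it the other way around $C$, and leave the second request on the arc.

In both cases the routes on $C$ are edge-disjoint and avoid the edges of all remaining blue segments.

For each demand, concatenate its routes on the cycles of $K$ between its two terminals. This gives edge-disjoint paths in $K$. Each edge they use belongs to a discarded segment or to a segment with a red terminal. Charging the corresponding sides proves the lemma. ∎

**Lemma 11.** From a $b$-planarization one can compute in polynomial time a packing in $G$ of defect $O(b)$.

*Proof.* Call a tile *old* if it has more than one vertex and is incident with a deleted bundle. There are at most $2b$ old tiles. Let $R$ consist of the deleted bundles and all bundles incident with old tiles. By (T2), $|R|\le b+2b\Delta$. Let $E_R$ be the set of edges in these bundles.

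Route the demands of the bundles in $R$ in each incident tile $T$ as follows.

- If $T$ is a single vertex, use paths of length zero.
- If $T$ is old, use its drawing in $D_T$. Route each demand within the part of the outer boundary walk of $G[T]$ between its two edges. Each side on this walk is used at most once.
- Otherwise $T$ has no deleted bundle, and its bundles in $R$ are exactly those leading to old tiles. Colour these red and the others blue, and apply Lemma 10.

We apply Lemma 10 at most $|R|$ times. So $O(b)$ faces are marked, and all but $O(b)$ demands are routed at both ends.

The *boundary* of a face is the set of edges with exactly one side on it. The packing has three kinds of members:

- **(a)** the boundaries of the unmarked faces of $G_1$ that are incident with no vertex of an old tile;
- **(b)** for each old tile $T$, the boundaries of the bounded faces of $G[T]$ in $D_T$;
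- **(c)** for each demand routed at both ends, the cycle formed by its two edges and its two routes.

All of these belong to $Z(G)$, since identifying copies of a vertex keeps degrees even.

*Each edge is used at most twice.* An edge of $E_R$ lies only in members of kind (c), and it belongs to at most two demands. For an edge inside an old tile, each of its two sides in $D_T$ accounts for at most one member, of kind (b) or (c).

For any other edge, each of its two sides in $G_1$ accounts for at most one member, of kind (a) or (c). Indeed, a side charged in Lemma 10 lies on a face that is marked or is incident with an old tile, and such faces are excluded from (a).

*The rank.* Let $G_2$ be $G_1$ with the old tiles deleted. The face boundaries of $G_2$ span $Z(G_2)$. Each old tile is connected, so it lies in one face of $G_2$. Every face of $G_2$ containing no old tile is a face of $G_1$, and it appears in (a) unless it is marked. Thus the members of kind (a) have rank at least $\dim Z(G_2)-O(b)$.

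The members of kind (b) have rank $\sum_{T\text{ old}}\dim Z(G[T])$. They share no edge with those of kind (a).

There are at least $|E_R|-O(b)$ members of kind (c). Their restrictions to $E_R$ are distinct pairs of consecutive edges in disjoint linear orders, so these restrictions are independent. Members of kinds (a) and (b) avoid $E_R$. The three ranks therefore add up.

Finally, $G$ is obtained from the disjoint union of $G_2$ and the old tiles by at most $b$ vertex identifications and $|E_R|$ edge insertions. Each operation raises the dimension of the cycle space by at most one. Hence
$$\dim Z(G)\le\dim Z(G_2)+\sum_{T\text{ old}}\dim Z(G[T])+|E_R|+b ,$$
and the defect is $O(b)$. ∎

## 7. Proof of Theorem 1

By §2, we may assume that $G$ is reduced. Lemma 7 gives $N\le A_1k$. Lemmas 11 and 4 turn a $b$-planarization into an embedding of $G$ of Euler genus at most $A_2b$. Here $A_1,A_2\ge1$ are absolute constants; in particular, they do not depend on $\varepsilon$.

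Apply Lemma 9 with $\varepsilon=1/(48A_1A_2)$. From an embedding of Euler genus $k$ we obtain, in polynomial time, an embedding of Euler genus
$$k'\le A_2\,(24\varepsilon A_1k+C_\varepsilon g)=\frac k2+A_2C_\varepsilon g .$$

Start with an arbitrary rotation system, for which $k\le|E(G)|$. Replace the current embedding by the new one as long as $k'<k$. This happens at most $|E(G)|$ times. When the process stops, we have $k\le k'\le k/2+A_2C_\varepsilon g$. So $k\le2A_2C_\varepsilon\,g$. ∎

## 8. Orientable genus

Lemma 4 chooses edge signatures freely, so the algorithm may output a nonorientable surface. Twisted bands can make the orientable genus much larger than the Euler genus, as Auslander, Brown and Youngs showed [ABY]. We use this effect to encode Min-UnCut.

### Proof of Theorem 2

**Construction.** Put $h=3(wm+1)$. For each vertex $v$ of $H$, let $q=w\deg v$ and build the following planar gadget. Take $h$ concentric cycles
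$$C_j=a_{j,1}\,b_{j,1}\,a_{j,2}\,b_{j,2}\cdots a_{j,q}\,b_{j,q}\qquad(1\le j\le h).$$
Add the *spokes* $b_{j,i}a_{j+1,i}$ for $j<h$, and suppress the degree-2 vertices $a_{1,i}$.

Divide the *ports* $b_{h,1},\dots,b_{h,q}$ into blocks of $w$ consecutive ports, one block for each edge at $v$. For each edge $uv$ of $H$ and each $i\le w$, join the $i$-th port of its block at $u$ to the $i$-th port of its block at $v$. The resulting graph $G$ is simple, connected and cubic.

**Upper bound.** Take an optimal 2-colouring of $H$. Draw each gadget in an oriented disc, with indices increasing clockwise or counterclockwise according to its colour. Regard the discs as vertices. This gives a rotation system of the multigraph in which every edge of $H$ has multiplicity $w$, and $G$ embeds in the corresponding orientable surface.

For a bichromatic edge of $H$, the $w$ copies appear in opposite orders at their two ends, so they bound $w-1$ faces of length two. Euler's formula gives
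$$2\gamma(G)\le2-|V(H)|+wm-(w-1)(m-\mathrm{uc}(H))\le m+(w-1)\,\mathrm{uc}(H).$$

**Lower bound.** Given an orientable embedding of $G$ of genus $\gamma$, we find in polynomial time a colouring with at most $2\gamma/(w-1)$ monochromatic edges. If $\gamma>wm$, any colouring works. So assume $\gamma\le wm$.

We use the standard fact that the genera of the rotation systems induced on vertex-disjoint connected subgraphs sum to at most $\gamma$. It holds because these subgraphs have disjoint regular neighbourhoods in the surface.

Each gadget contains $wm+1$ disjoint subgraphs consisting of three consecutive cycles and the spokes between them. At least one of these has induced genus zero; choose one. It is a subdivision of a 3-connected planar graph, the graph of a truncated trapezohedron. By Whitney's theorem, its rotation system is that of the concentric drawing or its mirror image.

In particular, all outward spokes leave its middle cycle $C_j$ on the same side. Colour $v$ according to whether this side is the left or the right when $C_j$ is traversed in order of increasing index.

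The paths $b_{j,i}\,a_{j+1,i}\,b_{j+1,i}\cdots b_{h,i}$ are disjoint and join the middle cycle to the ports. For an edge $uv$ of $H$, they extend through its two blocks to $w$ disjoint paths between the chosen middle cycles of $u$ and $v$. Let $Y_{uv}$ consist of these $w$ paths and, on each of the two middle cycles, the subpath through their $w$ ends in order of index. The graphs $Y_{uv}$ are pairwise vertex-disjoint.

In $Y_{uv}$, contract the two subpaths and suppress the vertices of degree 2. This preserves the induced genus and leaves two vertices joined by $w$ edges. If $u$ and $v$ have the same colour, then both rotations are $(1,2,\dots,w)$, or both are its reverse. A facial walk then shifts the edge index by 2 on each round trip. Since $w$ is odd, there is exactly one face, and the induced genus is $(w-1)/2$.

Thus at most $2\gamma/(w-1)$ edges of $H$ are monochromatic. ∎

### Proof of Corollary 3

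For Min-UnCut we may treat components separately and assume $\mathrm{uc}(H)\ge1$. Fix $\alpha\ge1$ and $\eta>0$, and take the least odd $w\ge3$ with $w-1\ge\alpha m/\eta$. If $\gamma(G)\le\gamma'\le\alpha\gamma(G)$, then Theorem 2 gives
$$\mathrm{uc}(H)\le\frac{2\gamma'}{w-1}\le(\alpha+\eta)\,\mathrm{uc}(H).$$
Moreover, an embedding of genus $\gamma'$ yields a colouring with at most $2\gamma'/(w-1)$ monochromatic edges. So an $\alpha$-approximation for the genus of cubic graphs gives an $(\alpha+\eta)$-approximation for Min-UnCut.

For (a), note that $\mathrm{uc}(H)$ is at most the size of a maximum cut. Hence a $(1+\delta)$-approximate solution of Min-UnCut is a $(1-\delta)$-approximate maximum cut. Max-Cut is APX-hard [PY], which proves (a).

For (b), apply the main theorem of [OAI]: for every fixed $C>1$, approximating Min-UnCut within a factor $C$ is NP-hard, even on simple unweighted graphs. ∎
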